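# Counting Barriers to Dimension Reduction in Arbitrary Normed Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** How well can an $n$-point metric space be represented in a $d$-dimensional normed space, if the norm may be designed for that metric? For $d=O(\log n)$, the case raised by Johnson and Lindenstrauss, the optimal distortion was known only to lie between $\Omega(\log n/\log\log n)$ and $O(\log n)$. We show that it is $\Theta(\log n)$, so Bourgain's Euclidean embedding is optimal among all norms of this dimension. More generally, the optimal distortion is $\Theta(\log n/\log(2+d/\log n))$ whenever $\log n\le d\le n$. The proof compares neighbors with non-neighbors at a single scale and counts graphs. Its main step shows that, in any norm, $2n$ linear functionals detect all but $O(n^{7/4})$ of the far pairs among $n$ points. Finally, we show that the dimension needed for a fixed distortion strictly between $2$ and $3$ is $\sqrt n$, up to a logarithmic factor.

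## 1 Introduction

Every $n$-point metric space embeds into Euclidean space of dimension $O(\log n)$ with distortion $O(\log n)$ (Bourgain, 1985; Johnson and Lindenstrauss, 1984). Expanders show that a Euclidean target cannot do better (Linial et al., 1995). A general norm has far more freedom, since its unit ball can have a separate facet for every pair of input points. We ask how much this freedom is worth.

**Definition 1.** A map $f$ from a metric space $(V,\rho)$ to a normed space has *distortion at most* $\alpha$ if, after scaling,
$$\rho(u,v)/\alpha\le\|f(u)-f(v)\|\le\rho(u,v)\quad\text{for all }u,v\in V.$$
Let $D(n,d)$ be the infimum of those $\alpha$ for which every $n$-point metric space embeds with distortion at most $\alpha$ into some normed space of dimension at most $d$. The norm may depend on the metric.

The inverse function of $D$ is the *metric dimension reduction modulus* $k_n^\alpha(\ell_\infty)$ of Naor (2018). The order of $D(n,d)$ was known for $d\ge(\log n)^{1+\Omega(1)}$, and the modulus was recently determined in the range $d\le c_0\log n$, where $c_0$ is a small constant. The window between these ranges remained open. For example, it was not known whether distortion $O(\log n/\log\log n)$ is always achievable in dimension $100\log n$.

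We close this window using an idea from the work of Snoeck, Bergam and Verma (2025) on data visualization. They keep only one feature of an embedding, namely that neighbors are close and non-neighbors are far. They then place the embeddings of all graphs in one space, round them to a net, and observe that the rounded picture determines the graph. Since graphs are numerous, the dimension must be large.

When each graph brings its own norm, the rounded picture no longer determines the graph. We show that a little extra information still confines the graph to a sparse set of pairs. This suffices to count the embeddings of the following kind.

**Definition 2.** Let $G$ be a graph on $V=[n]$ and let $X$ be a normed space. A map $f:V\to X$ is *short* if $\|f(u)-f(v)\|\le1$ for every edge $uv$. It is *crowded* if $\|f(u)-f(v)\|\le12$ for more than $n^{7/4}$ ordered pairs $(u,v)$.

Our main results are the following.

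- **The optimal distortion.** For $\log n\le d\le n$,
$$D(n,d)=\Theta\Big(\frac{\log n}{\log(2+d/\log n)}\Big).$$
Equivalently, distortion $\alpha\le\log n$ requires dimension $\Theta(\log n)\cdot n^{\Theta(1/\alpha)}$. The lower bound is new. See Theorem 5 and Corollary 10.

- **Crowding of typical graphs.** For almost every $\Delta$-regular graph with $80\le\Delta\le n^{1/20}$, every short map into every normed space of dimension at most $\Delta\log n/(600\log\Delta)$ is crowded. See Theorem 6.

- **Small distortion.** Distortion $2+\varepsilon$ is achievable in dimension $O(\varepsilon^{-2}\sqrt n\log n)$, while distortion below $3$ requires $\Omega(\sqrt n)$. To our knowledge, no sublinear upper bound was known below distortion $3$. See Theorem 11.

## 2 Related Work

### 2.1 Dimension Reduction for General Metrics

The problem originates with Johnson and Lindenstrauss (1984) and Bourgain (1985). Johnson, Lindenstrauss and Schechtman (1987) proved that dimension $O_\alpha(n^{C/\alpha})$ suffices for distortion $\alpha$. Matoušek (1996) and Abraham, Bartal and Neiman (2011) refined this bound.

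In the other direction, Arias-de-Reyna and Rodríguez-Piazza (1992) showed that distortion below $2$ requires linear dimension. Matoušek (1996) proved a lower bound of the form $n^{c/\alpha}$ using sign patterns, and Naor (2017) gave a spectral proof. These methods yield $D(n,d)=\Omega(\log n/\log d)$.

The closest work is that of Altschuler and Tikhomirov (2025a,b). They answered a question of Naor (2018) by determining $k_n^\alpha(\ell_\infty)$ up to constants for $\alpha=\Omega(\log n)$. They take a union bound over a net of all $d$-dimensional norms. That net has $\exp(e^{\Theta(d)})$ elements, which restricts the argument to $d\le c_0\log n$.

Other recent progress concerns restricted inputs, such as subsets of $\ell_2$ (Jain, 2026) and of $\ell_p$ (Naor and Ren, 2026).

### 2.2 Counting Arguments

Counting embeddings into one fixed space goes back to Bourgain (1985) and Matoušek (1996). We use it in the single-threshold form of Snoeck et al. (2025). We also borrow four other ideas:

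- Lemma 12 is a weak, discretized form of the polytope approximation theorem of Barvinok (2014).
- The greedy step of Lemma 7 follows the container method of Kleitman and Winston (1982).
- Its count of three-step walks resembles the proof of the Balog–Szemerédi–Gowers theorem by Sudakov, Szemerédi and Vu (2005).
- Rounding displacements along a tree is familiar from metric compression (Indyk and Wagner, 2017).

## 3 Preliminaries

Logarithms are natural and $n\ge3$. "Large $n$" means $n$ above a universal constant. We write $B_X$ for the closed unit ball of $X$, $X^*$ for its dual, and $\mathcal G_{n,\Delta}$ for the set of simple $\Delta$-regular graphs on $[n]$. We use the standard volume estimate.

**Observation 3.** A ball of radius $R$ in a $d$-dimensional normed space contains an $r$-net with at most $(1+2R/r)^d$ points.

Proofs not given in the main text appear in the Appendix.

### 3.1 An Elementary Observation about Tailored Norms

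A tailored norm can separate neighbors from non-neighbors by a factor of almost $2$ in logarithmic dimension. Arias-de-Reyna and Rodríguez-Piazza (1992) study the related case of metrics with distances in $[1,2]$.

**Proposition 4.** Let $0<\varepsilon<1/5$. Every $n$-vertex graph maps into a normed space of dimension $O(\varepsilon^{-2}\log n)$ so that edges have length at most $1+3\varepsilon$ and non-edges have length at least $2-2\varepsilon$.

*Proof.* Choose Euclidean unit vectors $e_v$ in dimension $O(\varepsilon^{-2}\log n)$ with $|\langle e_u,e_v\rangle|\le\varepsilon$ for $u\ne v$. On their span, let $\|w\|$ be the maximum of $|\langle e_a,w\rangle|$ over vertices $a$ and of $|\langle e_a-e_b,w\rangle|$ over non-edges $ab$. Map $v$ to $e_v$. A non-edge has length at least $2-2\varepsilon$ by its own test. An edge shares at most one endpoint with any non-edge, so its length is at most $1+3\varepsilon$. ∎

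Snoeck et al. (2025) state an $\Omega(n)$ dimension bound for separation factors in $(1,2)$, minimized over all normed spaces. By Proposition 4, that bound must be read with one space fixed for all graphs, which is the setting of its proof. The proposition also shows that Theorem 6 below fails if the number $12$ in Definition 2 is replaced by one smaller than $2$.

## 4 The Optimal Distortion

### 4.1 Lower Bounds

**Theorem 5.** There is a universal $c>0$ such that, for all $1\le d\le n$,
$$D(n,d)\ge c\,\frac{n^{1/(4d)}\log n}{\log(2+d/\log n)}.$$

For $d\le c_0\log n$, this recovers the bound of Altschuler and Tikhomirov (2025b) on the modulus. Theorem 5 follows from a statement about a single scale.

**Theorem 6.** Let $n$ be large, let $80\le\Delta\le n^{1/20}$, and let $n\Delta$ be even. All but a fraction $n^{-n\Delta/20}$ of the graphs in $\mathcal G_{n,\Delta}$ have the following property. Every short map into a normed space of dimension at most
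$$\frac{\Delta\log n}{600\log\Delta}$$
is crowded.

The intuition is a comparison of description lengths. A typical $\Delta$-regular graph takes about $\Delta\log n$ bits per vertex to describe, whereas a rounded point or functional takes roughly $d$ bits. We cannot afford to describe the norm to constant accuracy, but we can afford a few functionals per vertex. The next lemma shows that two per vertex are enough. It holds for arbitrary functions.

Say that $\varphi:V\to\mathbb R$ *cuts* the pair $(u,v)$ if $|\varphi(u)-\varphi(v)|>1$.

**Lemma 7 (few tests).** Let $\mathcal F$ be a nonempty family of real functions on an $n$-point set $V$. Call $(u,v)$ *far* if $|\varphi(u)-\varphi(v)|>5$ for some $\varphi\in\mathcal F$. Then there is a list of $2n$ members of $\mathcal F$ that together cut all but at most $22n^{7/4}$ of the far ordered pairs.

*Proof.* We select functions in two stages and then count the far pairs that remain uncut.

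*First stage.* Start with $Q=V\times V$. While some $\varphi\in\mathcal F$ cuts more than $n$ pairs of $Q$, select it and delete those pairs from $Q$. This selects fewer than $n$ functions. The final set $Q$ is symmetric, and
$$\text{every }\varphi\in\mathcal F\text{ cuts at most }n\text{ pairs of }Q.\tag{1}$$

*Second stage.* Keep $Q$ fixed, put $m=n^{3/4}$, and define
$$A(x,\varphi)=\{w:(x,w)\in Q,\ |\varphi(x)-\varphi(w)|\le1\}.$$
Call $x$ *pinned* if $|A(x,\varphi)|\le m$ for some $\varphi\in\mathcal F$. For each pinned $x$, select one such function. Pad the list to length $2n$ arbitrarily, allowing repetitions.

Every uncut pair lies in $Q$, and at most $2nm=2n^{7/4}$ uncut pairs have a pinned endpoint. It remains to bound the number of far pairs in $Q$ with no pinned endpoint.

*Counting walks.* A *walk* is a quadruple $(w,a,b,w')$ whose three consecutive pairs lie in $Q$. Call $(w,w')$ *poor* if at most $5n^{5/4}$ walks have these ends. In total, at most $5n^{13/4}$ walks have poor ends.

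Let $(x,y)\in Q$ be far with neither endpoint pinned. Choose $\varphi\in\mathcal F$ with $|\varphi(x)-\varphi(y)|>5$. Call $w$ *bad* if $\varphi$ cuts more than $2n^{1/4}$ pairs $(w,a)\in Q$. By (1), at most $m/2$ vertices are bad. Hence $A(x,\varphi)$ and $A(y,\varphi)$ each contain at least $m/2$ vertices that are not bad.

Take such vertices $w\in A(x,\varphi)$ and $w'\in A(y,\varphi)$. Then $|\varphi(w)-\varphi(w')|>3$, so $\varphi$ cuts a step of every walk from $w$ to $w'$. The first step is cut in at most $2n^{1/4}\cdot n$ of these walks, and the same holds for the last step. By (1), the middle step is cut in at most $n$ of them. So $(w,w')$ is poor.

Thus $(x,y)$ is the middle step of at least $m^2/4$ walks $(w,x,y,w')$ with poor ends. A walk determines its middle step. The number of such pairs $(x,y)$ is therefore at most $5n^{13/4}/(m^2/4)=20n^{7/4}$. ∎

To record the selected functionals we need a net, and the net must be chosen before the norm is known. Lemma 12 in the Appendix provides a small family of reference norms that approximates every norm within a factor polynomial in $\lambda=20+d/\log n$. This crude approximation affects only the mesh of the net. It costs $O(\log\lambda)$ bits per coordinate and causes no loss in distortion.

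**Lemma 8 (containers).** Let $n$ be large, let $1\le d\le n^{1/10}$, and put $\lambda=20+d/\log n$. There is a family $\mathcal C$ of symmetric subsets of $V\times V$ such that:

1. $|\mathcal C|\le(en)^n\lambda^{15nd}$, and each member has at most $23n^{7/4}$ elements.
2. If a graph on $V$ has a short, uncrowded map into a normed space of dimension at most $d$, then some member of $\mathcal C$ contains all its edges.

*Proof.* Let $\mathcal Y$ be the family of Lemma 12 and put $\tau=2\lambda^3$. For each $Y\in\mathcal Y$, fix a $\frac14$-net $N_Y$ of $2\tau B_Y$ and a $\frac1{8\tau}$-net $N_Y^*$ of $B_{Y^*}$. By Observation 3, each can be taken to have at most $(1+16\tau)^d\le\lambda^{5d}$ points.

Let $f:V\to X$ be a short, uncrowded map of a graph $G$. By enlarging $X$, we may assume $\dim X=d$. Identify $X$ with $\mathbb R^d$ and choose $Y\in\mathcal Y$ so that $\|\cdot\|_X\le\|\cdot\|_Y\le\tau\|\cdot\|_X$. Then
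$$\|\cdot\|_{Y^*}\le\|\cdot\|_{X^*}\le\tau\|\cdot\|_{Y^*}.$$

*Rounding the points.* Choose a rooted spanning tree in each component of $G$. Translate the image of each component so that its root maps to $0$. This preserves distances within components.

We build $g:V\to\mathbb R^d$ with $\|g(v)-f(v)\|_Y\le\frac14$, starting from $g=0$ at the roots. If $v$ has parent $p$, then $\|f(v)-g(p)\|_Y\le\tau+\frac14\le2\tau$. Choose $z_v\in N_Y$ within $Y$-distance $\frac14$ of $f(v)-g(p)$, and set $g(v)=g(p)+z_v$. In particular, $\|g(v)-f(v)\|_X\le\frac14$ for all $v$.

*Rounding the functionals.* Let $\mathcal D=\{\psi\in N_Y^*:\|\psi\|_{X^*}\le\frac98\}$. Every element of $B_{X^*}$ lies in $B_{Y^*}$, so it is within $X^*$-distance $\frac18$ of a point of $N_Y^*$. That point belongs to $\mathcal D$. Hence
$$\tfrac78\|w\|_X\le\max_{\psi\in\mathcal D}|\psi(w)|\le\tfrac98\|w\|_X\quad\text{for all }w.$$

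Put $\mathcal F=\{\frac12\psi\circ g:\psi\in\mathcal D\}$. No member of $\mathcal F$ cuts an edge of $G$, because $\frac12\cdot\frac98\cdot\frac32<1$. Every pair with $\|f(u)-f(v)\|_X>12$ is far in the sense of Lemma 7, because $\frac12\cdot\frac78\cdot\frac{23}2>5$.

*The container.* Apply Lemma 7 to $\mathcal F$. Let $C$ consist of the pairs that lie in a common tree and are cut by none of the $2n$ selected functions. Then $C$ contains every edge of $G$. At most $22n^{7/4}$ of its pairs are far. Its other pairs were at distance at most $12$ under the original map, so there are at most $n^{7/4}$ of them.

Let $\mathcal C$ be the family of all sets $C$ that arise in this way. Each one is determined by the following data, without further reference to $X$:

- the norm $Y$, with at most $e^n$ choices;
- the rooted forest, with at most $n^n$ choices;
- the increments $z_v$, with at most $\lambda^{5nd}$ choices;
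- a list of $2n$ members of $N_Y^*$, with at most $\lambda^{10nd}$ choices.

Multiplying these counts gives the bound on $|\mathcal C|$. ∎

A random regular graph lies in a given container with probability at most $n^{-n\Delta/10}$, so a union bound gives Theorem 6. For Theorem 5 we take $\Delta$ polynomial in $2+d/\log n$. A crowded map then places two vertices at graph distance $\Omega(\log n/\log\Delta)$ within constant distance of each other. The calculations are in Appendix B.1.

### 4.2 Upper Bounds

The matching upper bounds are known.

**Theorem 9.** There is a universal constant $C$ such that the following hold.

1. (Abraham et al., 2011.) For $1\le s\le\log n$, every $n$-point metric space embeds into $\ell_\infty^d$ with $d\le e^{Cs}\log n$ and distortion at most $C\log n/s$.
2. (Bourgain, 1985, with random projection; also recorded in Altschuler and Tikhomirov, 2025b.) $D(n,\lceil\log n\rceil)\le C\log n$.

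Combining this with Theorem 5 gives the full tradeoff.

**Corollary 10.** For $\log n\le d\le n$,
$$D(n,d)=\Theta\Big(\frac{\log n}{\log(2+d/\log n)}\Big).$$
Moreover, there are universal $c,C>0$ such that, for $1\le\alpha\le\log n$,
$$c\,n^{c/\alpha}\log n\le k_n^\alpha(\ell_\infty)\le C\,n^{C/\alpha}\log n.$$

The earlier lower bounds gave the maximum of $n^{c/\alpha}$ and $c\log n$. Corollary 10 shows that the two costs multiply.

## 5 Embeddings with Small Distortion

Corollary 10 leaves the constant in the exponent undetermined, and here the choice of norm does matter. A norm fixed in advance needs dimension $\Omega_\alpha(n)$ for every distortion $\alpha<3$ (Matoušek, 1996). For tailored norms, linear dimension stops being necessary just above $2$.

**Theorem 11.**

1. For $0<\varepsilon\le1$, we have $D(n,d)\le2+\varepsilon$ for some $d=O(\varepsilon^{-2}\sqrt n\log n)$.
2. If $D(n,d)<3$, then $d=\Omega(\sqrt n)$.

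The new assertion is the first. It extends Proposition 4 to all scales by subtracting a bump function centered at one point from a bump centered at the other. The second assertion is the sign-pattern method of Arias-de-Reyna and Rodríguez-Piazza (1992) and Matoušek (1996), applied to a projective plane. We include it for completeness. Both proofs are in Appendix B.2.

## 6 Discussion

For $d\ge C\log n$ with $C$ large, designing the norm improves the worst-case distortion by at most a constant factor over $\ell_\infty^d$. In particular, distortion $o(\log n)$ requires dimension $\omega(\log n)$. The obstruction already appears at a single distance threshold in typical sparse graphs.

Three questions remain. First, we do not know the exact exponent of $n$ in $k_n^\alpha(\ell_\infty)$ for $\alpha\ge3$ or at $\alpha=2$. Second, our hard instances have degree growing with $d/\log n$. Do random cubic graphs also require distortion $\Omega(\log n)$ in dimension $C\log n$ for every fixed $C$? Third, it would be useful to find the smallest crowding radius for which a bound like Theorem 6 holds. Our results place it between $2$ and $12$.

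## References

- I. Abraham, Y. Bartal, O. Neiman. Advances in metric embedding theory. *Adv. Math.* 228, 2011.
- D. J. Altschuler, K. Tikhomirov. Universal geometric non-embedding of random regular graphs. arXiv:2501.09142, 2025a.
- D. J. Altschuler, K. Tikhomirov. Metric dimension reduction modulus for superlogarithmic distortion. arXiv:2507.02785, 2025b.
- J. Arias-de-Reyna, L. Rodríguez-Piazza. Finite metric spaces needing high dimension for Lipschitz embeddings in Banach spaces. *Israel J. Math.* 79, 1992.
- A. Barvinok. Thrifty approximations of convex bodies by polytopes. *IMRN*, 2014.
- J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. *Israel J. Math.* 52, 1985.
- P. Indyk, T. Wagner. Near-optimal (Euclidean) metric compression. *SODA*, 2017.
- V. Jain. The sharp dimension bound in the Johnson–Lindenstrauss lemma. arXiv:2608.13782, 2026.
- W. B. Johnson, J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26, 1984.
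- W. B. Johnson, J. Lindenstrauss, G. Schechtman. On Lipschitz embedding of finite metric spaces in low dimensional normed spaces. *Lecture Notes in Math.* 1267, 1987.
- D. J. Kleitman, K. J. Winston. On the number of graphs without 4-cycles. *Discrete Math.* 41, 1982.
- N. Linial, E. London, Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. *Combinatorica* 15, 1995.
- J. Matoušek. On the distortion required for embedding finite metric spaces into normed spaces. *Israel J. Math.* 93, 1996.
- B. D. McKay. Asymptotics for symmetric 0-1 matrices with prescribed row sums. *Ars Combin.* 19A, 1985.
- A. Naor. A spectral gap precludes low-dimensional embeddings. *SoCG*, 2017.
- A. Naor. Metric dimension reduction: a snapshot of the Ribe program. *Proc. ICM*, 2018.
- A. Naor, K. Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079, 2026.
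- S. Snoeck, N. Bergam, N. Verma. Compressibility barriers to neighborhood-preserving data visualization. arXiv:2508.07119, 2025.
- B. Sudakov, E. Szemerédi, V. H. Vu. On a question of Erdős and Moser. *Duke Math. J.* 129, 2005.
- M. Thorup, U. Zwick. Compact routing schemes. *SPAA*, 2001.
- H. E. Warren. Lower bounds for approximation by nonlinear manifolds. *Trans. AMS* 133, 1968.

## Appendix A. Useful Supporting Results

**Lemma 12 (reference norms).** Let $n$ be large, let $1\le d\le n^{1/10}$, and put $\lambda=20+d/\log n$. There is a family $\mathcal Y$ of at most $e^n$ norms on $\mathbb R^d$ with the following property. Every $d$-dimensional normed space $X$ can be identified linearly with $\mathbb R^d$ so that, for some $Y\in\mathcal Y$,
$$\|\cdot\|_X\le\|\cdot\|_Y\le2\lambda^3\|\cdot\|_X.$$

*Proof.* By Auerbach's lemma, we may choose coordinates with $\|\cdot\|_\infty\le\|\cdot\|_X\le\|\cdot\|_1$. Let $S=B_X\cap\frac1{4d}\mathbb Z^d$. If $v\in B_X$, then rounding $\frac34v$ to the grid moves it by at most $\frac18$ in $X$ and gives a point of $S$. Thus every linear functional $\varphi$ satisfies
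$$\max_S|\varphi|\ge\tfrac12\|\varphi\|_{X^*}.$$

Put $m=\lfloor\log n/(8\log\lambda)\rfloor$. For large $n$ we have $m\ge1$, and hence $m\ge\log n/(16\log\lambda)$. Let $p_1,\dots,p_N$ be a basis for the space of restrictions to $S$ of homogeneous polynomials of degree $m$. Since $\lambda\ge20$,
$$N\le\binom{d+m}m\le\big(e(1+16\lambda\log\lambda)\big)^m\le\lambda^{3m}\le n^{3/8}.$$

Choose $s_1,\dots,s_N\in S$ to maximize $|\det(p_i(s_j))|$. This maximum is positive. By Cramer's rule, for each $s\in S$ there are $c_1,\dots,c_N\in[-1,1]$ with $p_i(s)=\sum_jc_jp_i(s_j)$ for all $i$. By linearity the same identity holds for $\varphi^m$, so
$$\|\varphi\|_{X^*}\le2\max_S|\varphi|\le2N^{1/m}\max_j|\varphi(s_j)|\le2\lambda^3\max_j|\varphi(s_j)|.$$
Therefore $L=\operatorname{conv}\{\pm s_j\}$ satisfies $L\subseteq B_X\subseteq2\lambda^3L$. Let $Y$ have unit ball $L$.

The body $L$ is specified by a list of $\lfloor n^{3/8}\rfloor$ grid points in $[-1,1]^d$, with repetitions allowed. The number of such lists is at most $(8d+1)^{dn^{3/8}}\le e^n$. ∎

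**Lemma 13.** Let $n$ be large, let $1\le\Delta\le n^{1/20}$, and suppose $M=n\Delta/2$ is an integer. Then $|\mathcal G_{n,\Delta}|\ge(n/(3\Delta))^M$.

*Proof.* McKay (1985) proved that, for $\Delta=o(n^{1/3})$,
$$|\mathcal G_{n,\Delta}|=\frac{(2M)!}{M!\,2^M(\Delta!)^n}\exp\Big(-\frac{\Delta^2-1}4+o(1)\Big).$$
Now use $(2M)!/(M!\,2^M)\ge(2M/e)^M$ and $(\Delta!)^n\le\Delta^{2M}$. The count is at least $(n/(e\Delta))^Me^{-\Delta^2}$, and $(3/e)^M\ge e^{\Delta^2}$ for large $n$. ∎

**Lemma 14 (Thorup and Zwick, 2001).** Every $n$-point metric space $(V,\rho)$ has a nonempty subset $A$ of size $O(\sqrt n\log n)$ such that, for every $z\in V$,
$$|\{x:\rho(x,z)<\rho(x,A)\}|\le4\sqrt n.$$

**Lemma 15 (Warren, 1968).** If $m\ge v$, then $m$ real polynomials of degree at most $2$ in $v$ variables realize at most $(8em/v)^v$ sign patterns in $\{+,-\}^m$.

## Appendix B. Omitted Proofs

### B.1 Proofs from Section 4

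**Proof of Theorem 6.** Put $d=\lfloor\Delta\log n/(600\log\Delta)\rfloor$ and $M=n\Delta/2$. For large $n$ we have $1\le d\le n^{1/10}$. Also $\lambda=20+d/\log n\le\Delta$. Since $\Delta\ge80$, Lemma 8 gives
$$|\mathcal C|\le(en)^n\Delta^{15nd}\le n^{2n}\,n^{n\Delta/40}\le n^{n\Delta/20}.$$

A container has at most $12n^{7/4}$ unordered pairs of distinct vertices. It therefore contains at most
$$(12e\,n^{7/4}/M)^M=(24e\,n^{3/4}/\Delta)^M$$
graphs with $M$ edges. By Lemma 13, the fraction of $\mathcal G_{n,\Delta}$ that it contains is at most
$$(72e\,n^{-1/4})^M\le n^{-M/5}=n^{-n\Delta/10}.$$
Every graph without the stated property lies in some container. Summing over $\mathcal C$ completes the proof. ∎

**Proof of Theorem 5.** By decreasing $c$, we may assume that $n$ is large. Put $t=2+d/\log n$. If $t\ge n^{1/100}$, then $d\ge\log n$ and the claimed bound is at most $100e^{1/4}c$. It then follows from $D(n,d)\ge1$.

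Otherwise, let $\Delta$ be the least even integer that is at least $(600t)^2$. Then $80\le\Delta\le(601t)^2\le n^{1/20}$ and $\log\Delta\le21\log t$. Since $\log\Delta\le\sqrt\Delta$, we also have
$$\frac{\Delta\log n}{600\log\Delta}\ge t\log n\ge d.$$
Take a graph $G$ with the property in Theorem 6. Let $\rho$ be its graph distance truncated at $n$, so that $\rho$ is finite even if $G$ is disconnected.

Suppose $f$ embeds $\rho$ with distortion $\alpha$ in dimension at most $d$, scaled as in Definition 1. Then $f$ is short, and hence crowded. So some ball of radius $12$ contains the images of more than $n^{3/4}$ vertices.

Put $r=48n^{-1/(4d)}$. This ball can be covered by at most $n^{1/4}$ balls of radius $r$. Indeed, one ball suffices if $n^{1/(4d)}\le2$. Otherwise Observation 3 gives a cover of size at most $(1+n^{1/(4d)}/2)^d\le n^{1/4}$. Hence some set $U$ of more than $\sqrt n$ vertices has an image of diameter at most $2r$.

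Put $s=\log n/(3\log\Delta)$ and fix $x\in U$. At most $2\Delta^s=2n^{1/3}<\sqrt n$ vertices lie within distance $s$ of $x$. So some $y\in U$ has $\rho(x,y)>s$, and
$$\alpha\ge\frac s{2r}\ge\frac{n^{1/(4d)}\log n}{6048\log t}.\qquad∎$$

**Proof of Corollary 10.** The lower bound on $D(n,d)$ is Theorem 5. Let $C\ge1$ be as in Theorem 9. If $d\ge e^C\log n$, the upper bound follows from its first part with $s=C^{-1}\log(d/\log n)$. For smaller $d$, use its second part.

The upper bound on $k_n^\alpha(\ell_\infty)$ follows by taking $s=C\log n/\alpha$ when $\alpha\ge C$. For $\alpha<C$, use the isometric embedding into $\ell_\infty^n$.

For the lower bound, let $d=k_n^\alpha(\ell_\infty)\le n$. If $d\ge\log n$, Theorem 5 gives
$$3d/\log n\ge2+d/\log n\ge n^{c/\alpha}.$$
If $d<\log n$, it gives $\alpha=\Omega(n^{1/(4d)}\log n)$. Since $\alpha\le\log n$, this forces both $d=\Omega(\log n)$ and $n^{c/\alpha}=O(1)$. ∎

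### B.2 Proofs from Section 5

**Proof of Theorem 11, part 1.** Take $A$ from Lemma 14. Put $r(x)=\rho(x,A)$ and
$$b_x(z)=\max\{r(x)-\rho(x,z),0\}.$$
Each $b_x$ is $1$-Lipschitz, and each $z$ lies in the support of at most $4\sqrt n$ of these functions.

Let $\eta=\varepsilon/20$ and $m=\lceil64\eta^{-2}\sqrt n\log n\rceil$. Using independent uniform signs $\sigma_{x,i}$, define
$$g_i=\sum_{y\in V}\sigma_{y,i}b_y\quad(1\le i\le m),\qquad h_x=\frac1m\sum_{i=1}^m\sigma_{x,i}g_i.$$

Fix $x,z,z'$. The increment of $h_x-b_x$ between $z$ and $z'$ is a sum of independent signed terms. At most $8m\sqrt n$ of them are nonzero, and each has size at most $\rho(z,z')/m$. By Hoeffding's inequality, the increment exceeds $\eta\rho(z,z')$ in absolute value with probability at most
$$2\exp\big(-\eta^2m/(16\sqrt n)\big)\le2n^{-4}.$$
By a union bound over the $n^3$ triples, we can fix the signs so that every $h_x-b_x$ is $\eta$-Lipschitz.

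Let $W$ be the span of the functions $g_i$ and the functions $\rho(a,\cdot)$ for $a\in A$. Take $W$ modulo constants, with the Lipschitz norm. Fix $z_0\in V$ and map $z$ to the functional $w\mapsto w(z)-w(z_0)$ in $W^*$. This map is $1$-Lipschitz, and $\dim W^*\le m+|A|$.

Consider $x,y$ at distance $t>0$, with $r(x)\ge r(y)$. We find a $1$-Lipschitz function $F$ with $F(x)-F(y)\ge t/2$.

- If $r(y)\le t/4$, take $F=\rho(a,\cdot)$, where $a\in A$ is nearest to $y$.
- If $r(x)\ge t/2$, take $F=b_x$.
- Otherwise $t/2<r(x)+r(y)<t$, and we take $F=b_x-b_y$. The two supports are disjoint. If $z$ lies in the first and $z'$ in the second, then
$$F(z)-F(z')\le t-\rho(x,z)-\rho(y,z')\le\rho(z,z').$$
For all other pairs, only one of the two bumps contributes. So $F$ is $1$-Lipschitz, and $F(x)-F(y)=r(x)+r(y)>t/2$.

In each case, replacing $b_x,b_y$ by $h_x,h_y$ gives an element of $W$ that differs from $F$ by a $2\eta$-Lipschitz function. The distortion is therefore at most $(1+2\eta)/(\frac12-2\eta)\le2+\varepsilon$. ∎

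**Proof of Theorem 11, part 2.** We may assume that $n$ is large. Choose a prime $q=\Omega(\sqrt n)$ with $3N\le n$, where $N=q^2+q+1$. Assign an arbitrary sign to each of the $m=N(q+1)$ incidences of the projective plane of order $q$.

Form a bipartite graph with one vertex for each point $z$ and two vertices $\ell^+,\ell^-$ for each line $\ell$. Join each $z\in\ell$ to the copy of $\ell$ indicated by the sign of that incidence. Add isolated vertices to reach $n$, and truncate the graph distance at $6$.

The vertices $\ell^+$ and $\ell^-$ have no common neighbor. A path of length $4$ between them would pass through two distinct points of $\ell$ with opposite signs. Its middle vertex would then be a copy of $\ell$ adjacent to both points, which is impossible. So $\rho(\ell^+,\ell^-)=6$.

If $D(n,d)<3$, there is a short map $f$ into a norm on $\mathbb R^d$ with $\|f(\ell^+)-f(\ell^-)\|>2$ for every $\ell$. Choose a functional $\varphi_\ell$ of norm one with $\varphi_\ell(f(\ell^+))-\varphi_\ell(f(\ell^-))>2$. Let $t_\ell$ be the midpoint of these two values. Then, for each $z\in\ell$, the number $\varphi_\ell(f(z))-t_\ell$ is nonzero and has the assigned sign.

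These are $m$ quadratic polynomials in $v=N(2d+1)$ variables, and they realize all $2^m$ sign patterns. By Lemma 15, either $m<v$ or $2^{m/v}\le8em/v$. In both cases $m/v<8$, so $2d+1>(q+1)/8$. ∎
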